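\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\newmdtheoremenv{result}{Result}
\theoremstyle{definition}
\newmdtheoremenv{algo}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Split}{\textnormal{\textsc{Split}}}
\newcommand{\Delete}{\textnormal{\textsc{Delete}}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\defect}{defect}
\DeclareMathOperator{\score}{score}

\title{Fully Dynamic $O(k\log k)$-Spanners against Adaptive Adversaries\\ in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
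\maketitle

\begin{abstract}
Every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges. Spanners of nearly this size can be maintained in polylogarithmic time per edge update, provided that the updates do not depend on the output. Against an \textbf{adaptive adversary}, the constant-stretch algorithms in the literature need polynomial update time.

\medskip
We maintain a spanner with stretch $O(k\log k)$ and at most $n^{1+1/k}$ edges in $\polylog(n)$ amortized update time, for every $2\le k\le(\log n)^{1/3}$. The exponent of the update time does not depend on $k$, and the adversary may see all past random bits. The stretch is within a factor $O(\log k)$ of the best possible for this size, even in static graphs.

\medskip
The algorithm stores no path for the edges that it omits. It stores \textbf{stratified samples of random walks}, which force such paths to exist and can be repaired by taking the next sample from a precomputed list.
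\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

A \emph{$t$-spanner} of an undirected graph $G$ is a subgraph in which the endpoints of every edge of $G$ are at distance at most $t$~\cite{PS89}. It preserves all distances up to the factor $t$, called its \emph{stretch}. For each $k\ge1$, every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges~\cite{ADD93}. Dense graphs of high girth show that this size requires stretch $\Omega(k)$.

We consider maintaining a spanner under edge insertions and deletions. If the updates are fixed in advance, then stretch $2k-1$, size $\Ot(n^{1+1/k})$ and polylogarithmic update time can be achieved together~\cite{BKS12,FG19,BFH19}. These algorithms cluster the vertices around random centers. An adaptive adversary can delete the one edge that attaches a vertex to its cluster, and so force all edges of that vertex to be processed again.

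Much less is known against such an adversary. Ausiello, Franciosa and Italiano~\cite{AFI06} handle stretch $3$ and $5$ in $O(n)$ update time. Bernstein et al.~\cite{BBP22} obtain polylogarithmic update time, but their use of expanders makes the stretch polylogarithmic too. Bhattacharya, Saranurak and Sukprasert~\cite{BSS22} maintain a $3$-spanner in $\Ot(\sqrt n)$ time. They also maintain a $(2k-1)$-spanner with $O(\log n)$ amortized \emph{changes} per update, and leave open the gap between the two adversaries in update \emph{time}. Chuzhoy and Parter~\cite{CP25} give a deterministic algorithm with stretch $\mathrm{poly}(k)\cdot2^{O(1/\gamma^6)}$, size $n^{1+O(1/k)}$ and worst-case update time $n^{O(\gamma)}$, where $1/k\le\gamma\le1/400$. For constant stretch and size $n^{1.99}$, all of these results need polynomial update time.

There is a simple reason for this. Suppose an algorithm records a path in its spanner $H$ for each of the $m$ edges of $G$. Then some edge of $H$ lies on $m/|E(H)|$ of the paths, and the adversary can delete that edge. A fast algorithm needs some other way of knowing that its output is a spanner.

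\subsection{Our Contributions}

We close the gap in update time at the price of a factor $O(\log k)$ in the stretch.

\begin{result}\label{res:main}
For every $2\le k\le(\log n)^{1/3}$, a spanner with stretch $O(k\log k)$ and at most $n^{1+1/k}$ edges can be maintained in a fully dynamic graph in $\polylog(n)$ amortized update time. The algorithm is randomized and succeeds with high probability against an adaptive adversary.
\end{result}

In particular, for every fixed $\gamma>0$, size $n^{1+\gamma}$ is compatible with constant stretch and polylogarithmic update time. Edge weights in $[1,W]$ can be handled by running one copy for each power of two. This doubles the stretch and multiplies the size by $1+\log W$.

The main step concerns deletions only.

\begin{result}\label{res:dec}
Given a sufficiently dense graph with $m$ edges, one of the following can be done in $\Ot(m)$ total time. Either we move $m/\polylog(n)$ edges into much smaller subgraphs that overlap little. Or we maintain a sparse subgraph through $m/\polylog(n)$ adaptive deletions, which gives stretch $O(k\log k)$ to all edges outside an explicit set of size $O(m/\log^2n)$.
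\end{result}

\paragraph{Our techniques.}
Let $M=O(k\log k)$, and let $C$ be a small power of $n^{1/k}$. If random walks of length $M$ do not spread over a $1/C$ fraction of the graph, we find the small subgraphs of Result~\ref{res:dec}. Spreading is not enough, however. The walks from two nearby vertices may overlap in only a $1/C$ fraction of their mass. The adversary can delete just this part of a uniform sample, and replacing the sample then costs $C$ times as much as the attack.

We therefore stratify. When walks spread, the law of a longer walk is close to a mixture of $\mathrm{poly}(C)$ fixed distributions, which we call \emph{labels}. Each vertex sorts its precomputed walks into lists by a label drawn at their midpoints, and keeps a sample from each list in the spanner. For most nearby pairs, the overlap of their walks is itself close to a mixture of whole lists. Destroying the overlap thus requires destroying a constant fraction of some sample, which pays for the next one.

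These samples reach few vertices. To make two balls meet, we also keep a large \emph{bundle} of walks for each label. A path may switch between the walks of a bundle wherever they cross, and in $O(M)$ steps such paths reach almost everything that a true random walk reaches.

\paragraph{Relation to earlier techniques.}
Finding small non-expanding sets from walks that fail to spread goes back to~\cite{ST04,ABS15}. Our growth threshold, which causes the factor $\log k$, is of the kind used in Seymour's region growing~\cite{Sey95}. The labels are an instance of the sampling argument behind Wyner's common information~\cite{Wyn75}. Keeping one edge from each vertex to each cluster is standard~\cite{BS07}, and edge-disjoint pieces with small vertex overlap also underlie~\cite{CP25}. To bound the number of discarded samples, we compare their improbability with the number of bits that describe the adversary's influence. Arguments of this type for dynamic resampling appear in~\cite{AY26,HMR26}. Section~\ref{sec:full} uses the logarithmic method~\cite{BS80}, with released edges reinserted as in~\cite{BBP22}.

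\paragraph{What remains open.}
We do not reach stretch $2k-1$, or even $O(k)$. Our update time is amortized, the algorithm is Monte Carlo, and it does not report paths. We have not tried to optimize the constants or the exponent of $\log n$, which are large.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Logarithms are binary, $[r]:=\{1,\dots,r\}$, and $n$ is larger than an absolute constant. The notation $\Ot(\cdot)$ hides a fixed power of $\log n$. No hidden constant depends on $k$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability $n^{-\omega(1)}$. We take union bounds over polynomially many such events without comment. For a graph $F$, let $n_F$ be its number of non-isolated vertices.

\paragraph{Dynamic graphs.}
The graph $G$ is simple and unweighted, has $n$ vertices, and is initially empty. It undergoes polynomially many edge insertions and deletions. The adversary chooses each update knowing the entire state and all past random bits of the algorithm. An edge that is inserted again counts as a new edge. The algorithm reports every change to the spanner. All dictionaries are balanced search trees.

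\paragraph{Parameters.}
Fix $2\le k\le(\log n)^{1/3}$ and set
\begin{gather*}
\lambda:=\lceil\log n\rceil,\qquad Q:=\lfloor n^{1/(63k)}\rfloor,\qquad \beta:=\frac{\log Q}{2\lambda},\qquad M:=\Big\lceil\frac1\beta\ln\frac1\beta\Big\rceil,\\
C:=Q^3,\qquad R:=Q^{15},\qquad b:=Q^{30},\qquad D:=Q^{60},\\
\eta:=1/100,\qquad \eps:=\lambda^{-2},\qquad \delta:=1/Q.
\end{gather*}
Then $\beta=\Theta(1/k)$, $\beta\le1/4$ and $n^{2\beta}\le Q$. Also $M=O(k\log k)$ and $M\le\lambda/8$. Finally, $Q^\beta=2^{\Omega(\lambda^{1/3})}$ exceeds every fixed power of $\lambda$. In particular, $\delta\ll\eps\ll\eta$.

\paragraph{Concentration.}
We use the following standard inequalities.

\begin{proposition}[Chernoff--Hoeffding; cf.~\cite{Hoe63}]\label{prop:chernoff}
Let $X$ be a sum of independent random variables $X_i$, and let $t>0$.
\begin{enumerate}
\item[(a)] If each $X_i$ lies in an interval of length $a_i$, then $\E\, e^{s(X-\E X)}\le e^{s^2\sum a_i^2/8}$ for all real $s$. Hence $\Pr(|X-\E X|\ge t)\le2\exp(-2t^2/\sum a_i^2)$.
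\item[(b)] If each $X_i$ lies in $[0,1]$ and $\E X\le\mu$, then $\Pr(|X-\E X|\ge t)\le2\exp(-t^2/(2\mu+t))$ and $\Pr(X\ge2\mu+t)\le e^{-t}$.
\end{enumerate}
\end{proposition}

\begin{observation}\label{obs:estimate}
Let $\mu$ be a distribution on $N\le n^2$ points. W.h.p.:
\begin{enumerate}
\item[(a)] From $NR$ samples we can estimate $\min\{N\mu(x),C^2\}$ to within $\delta^2$, for all $x$.
\item[(b)] For $1\le r\le N$, from $\lceil\lambda^2N/r\rceil$ samples we can find an \emph{$r$-heavy set}: a set that contains every $x$ with $N\mu(x)\ge r$ and no $x$ with $N\mu(x)<r/4$.
\end{enumerate}
\end{observation}
\begin{proof}
Apply Proposition~\ref{prop:chernoff}(b) to the number of times that $x$ is drawn. In (a), this number is within $\delta^2R$ of $RN\mu(x)$ if $N\mu(x)\le2C^2$, since $\delta^4R/C^2=Q^5$. Otherwise it exceeds $C^2R$. In (b), keep the points drawn at least $\lambda^2/2$ times.
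\end{proof}

\section{A Decremental Algorithm for Dense Graphs}\label{sec:dec}

A \textbf{split} of an $m$-edge graph $F$ is a family of edge-disjoint subgraphs $F_j$ with
\begin{equation}\label{eq:split}
\sum_j|E(F_j)|\ge\frac m{\lambda^{11}}\qquad\text{and}\qquad\sum_jn_{F_j}^{1+4\beta}\le Q^{-\beta}\,n_F^{1+4\beta}.
\end{equation}

\begin{theorem}[Formalizing Result~\ref{res:dec}]\label{thm:dec}
Let $F$ be a simple graph with $n_F\le n$ and $m\ge Dn_F$ edges. There is an algorithm that w.h.p.\ takes $\Ot(m)$ total time and does one of the following.
\begin{itemize}
\item It returns a split of $F$ during preprocessing.
\item It processes up to $m/\lambda^5$ deletions from an adaptive adversary. It maintains a set $H$ of at most $Dn_F$ undeleted edges and a growing set of $O(\eps m)$ \emph{released} edges. The endpoints of every edge that is neither deleted nor released are at distance at most $24M+1$ in $H$.
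\end{itemize}
\end{theorem}

Released edges may still be used in $H$, and their deletions count towards the limit of $m/\lambda^5$.

We first give the procedure that searches for a split. We then describe the objects built in preprocessing: labels, bundles, lists and classes. Their properties do not refer to the deletions, so the adversary cannot affect them. The deletion algorithm and its analysis come last.

\subsection{Setup}

Let $d:=\lfloor m/(\lambda^{12}n_F)\rfloor\ge Q^{59}$. Replace each vertex $v$ by $\lceil\deg(v)/d\rceil$ \emph{nodes}, and distribute its edges so that each node gets at most $d$. Each edge gives two opposite \emph{arcs}. Add loops, each counting as one arc, until every node has exactly $d$ outgoing arcs. Let $V$ be the set of nodes and $N:=|V|$. There are at most $dn_F\le m/\lambda^{12}$ loops, and
\[
2m\le Nd\le3m,\qquad N\le5\lambda^{12}n_F,\qquad N\le n^2.
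\]
We measure distances between nodes, which can only overestimate distances between vertices. Let $P$ be the transition matrix of the random walk along arcs. It is symmetric, hence doubly stochastic.

We write $\E_x$ for the average over $x\in V$, and similarly for other finite index sets. A \emph{kernel} is a function $A:V\times V\to[0,\infty)$. For kernels $A,B$ and a set $S\subseteq V$, define
\[
A(x,S):=\E_y[A(x,y)\one_S(y)]\qquad\text{and}\qquad(AB)(x,z):=\E_y[A(x,y)B(y,z)].
\]
Powers of kernels refer to this product. For transition matrices we use the ordinary product, and $P(x,S):=\sum_{y\in S}P(x,y)$. We need three kernels:
\[
K(x,y):=N\cdot P^M(x,y),\qquad T(x,y):=\min\{K(x,y),C\},\qquad U:=KT.
\]
Both $K$ and $T$ are symmetric. Moreover $K(x,V)=1$, $U(x,V)\le1$ and $U\le C$.

\subsection{The \Split\ Procedure}

We will test two kinds of walks for spreading, so we state the test abstractly. A \textbf{walk process} first draws a \emph{seed} $\omega$. The seed determines a node $X_0$, transition matrices $P_i^\omega$ of a Markov chain $X_0,\dots,X_M$ on $V$, and sets $Y_i^\omega\subseteq V$. Let $\mu_i^\omega$ be the law of $X_i$ given $\omega$. We require:
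\begin{enumerate}
\item[(W1)] Seeds, and trajectories for a given seed, can be sampled in $\Ot(1)$ time.
\item[(W2)] $\E_\omega\,\mu_i^\omega(x)\le2/N$ for all $i$ and $x$.
\item[(W3)] For all $\omega$, $i<M$, $A\subseteq Y_i^\omega$ and $B\subseteq V$,
\[
\sum_{x\in A}P_i^\omega(x,B)\le2\sum_{x\in A}P(x,B)+\frac{|A|+|B|}{Q^2}.
\]
\end{enumerate}
A trajectory is \textbf{narrow} if $X_i\in Y_i^\omega$ and $\mu_i^\omega(X_i)>Q/N$ for every $0\le i\le M$.

\begin{algo}
\Split: given a walk process, do the following for each $0\le i<M$ and each power of two $r\in(Q/2,N]$.
\begin{enumerate}
\item Draw seeds $\omega_1,\dots,\omega_r$. Using Observation~\ref{obs:estimate}(b), find an $r$-heavy set $A_j$ for $\mu_i^{\omega_j}$ and an $r^{1-\beta}$-heavy set $B_j$ for $\mu_{i+1}^{\omega_j}$.
\item Put each edge that has an arc in some $A_j\times B_j$ into $F_j$, for one such $j$.
\item If $F_1,\dots,F_r$ satisfy~\eqref{eq:split}, return them.
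\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:split}
W.h.p., \Split\ takes $\Ot(m)$ time. If a random trajectory is narrow with probability more than $\eps$, then w.h.p.\ it returns a split.
\end{lemma}
\begin{proof}
There are at most $\lambda^2$ pairs $(i,r)$. For each pair, Step~1 samples $\Ot(Nr^\beta)\le\Ot(NQ)$ trajectories. By (W2) and Markov's inequality, $\Pr_\omega(N\mu_i^\omega(x)\ge r/4)\le8/r$. So w.h.p.\ each node lies in at most $\lambda^2$ sets $A_j$, and Step~2 takes $\Ot(1)$ time per edge.

The second inequality in~\eqref{eq:split} holds for every pair. Indeed, $n_{F_j}\le|A_j|+|B_j|\le8Nr^{\beta-1}$ and $(1-\beta)(1+4\beta)\ge1+2\beta$, so
\[
\sum_jn_{F_j}^{1+4\beta}\le(8N)^{1+4\beta}r^{-2\beta}\le(40\lambda^{12})^2\,n_F^{1+4\beta}\cdot2Q^{-2\beta}\le Q^{-\beta}n_F^{1+4\beta}.
\]

It remains to find a pair that collects enough edges. Along a narrow trajectory, let $\ell_i:=\log(N\mu_i^\omega(X_i))\in(\log Q,2\lambda]$. Some $i<M$ has $\ell_{i+1}\ge(1-\beta)\ell_i$, since otherwise $\ell_M\le2\lambda e^{-\beta M}\le2\lambda\beta=\log Q$. Let $r$ be the power of two with $r\le2^{\ell_i}<2r$. Then $X_i\in A^\omega$ and $X_{i+1}\in B^\omega$, where
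\[
A^\omega:=\{x\in Y_i^\omega:\ r\le N\mu_i^\omega(x)<2r\},\qquad B^\omega:=\{x:\ N\mu_{i+1}^\omega(x)\ge r^{1-\beta}\}.
\]
By averaging, there is a fixed pair $(i,r)$ for which this event has probability at least $\theta:=\lambda^{-4}$. Call a seed \emph{useful} if the event has conditional probability at least $\theta/2$ given that seed. A seed is useful with probability at least $\theta/2$. As $r>Q/2$, w.h.p.\ at least $\theta r/4$ of the drawn seeds are useful.

For a useful seed, $\sum_{x\in A^\omega}P_i^\omega(x,B^\omega)\ge\theta N/(4r)$. Also $|A^\omega|+|B^\omega|\le2NQ/r$. Hence (W3) gives $\sum_{x\in A^\omega}P(x,B^\omega)\ge\theta N/(16r)$. That is, at least $\theta Nd/(16r)$ arcs go from $A^\omega$ to $B^\omega$.

Now $A^{\omega_j}\subseteq A_j$ and $B^{\omega_j}\subseteq B_j$, and each arc is counted for at most $\lambda^2$ indices $j$. So the sets $A_j\times B_j$ contain at least $\theta^2Nd/(64\lambda^2)\ge m/(32\lambda^{10})$ distinct arcs. At most $m/\lambda^{12}$ of them are loops, and the rest belong to at least $m/\lambda^{11}$ edges.
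\end{proof}

Preprocessing stops whenever \Split\ returns a split. We first run it on the ordinary random walk: the seed is a uniform node $X_0$, and $P_i^\omega=P$, $Y_i^\omega=V$. If no split is returned, we may assume that trajectories are narrow with probability at most $\eps$.

Since $P$ is doubly stochastic, $\Pr(X_M=y,\ \mu_i^\omega(X_i)\le Q/N\mid X_0=x)\le Q/N$ for each $i$. As $(M+1)Q\le C$, a trajectory from $x$ ends at $y$ without being narrow with probability at most $T(x,y)/N$. Therefore
\begin{equation}\label{eq:Tmass}
\E_x\,T(x,V)\ge1-\eps.
\end{equation}

\subsection{Labels and Bundles}

\paragraph{Labels.}
For each \textbf{label} $w\in[R]$, draw a uniform node $o_w$. Using Observation~\ref{obs:estimate}(a), compute $\widetilde T_w(x)$ within $\delta$ of $T(o_w,x)$ for all $x$. Let $\phi_w(x)$ be $\max\{\widetilde T_w(x)-\delta,0\}/(1+\delta)$, rounded down to a multiple of $\delta$. Define the symmetric kernel
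\[
L(x,y):=\E_w[\phi_w(x)\phi_w(y)].
\]
It serves as an explicit approximation of $K^2$ from below.

\begin{lemma}\label{lem:labels}
W.h.p., for all $x,y\in V$ and $w\in[R]$:
\begin{enumerate}
\item[(a)] $\phi_w(x)\le C$, \ $\E_x\phi_w(x)\le1$ \ and \ $\E_w\phi_w(x)\le1$;
\item[(b)] $|\E_w\phi_w(x)-T(x,V)|\le5\delta$ \ and \ $\E_{w,x}\phi_w(x)\ge1-2\eps$;
\item[(c)] $L(x,y)\le K^2(x,y)+\delta$;
\item[(d)] $L(x,y)\le C$, \ $L(x,V)\le1$ \ and \ $\E_xL(x,V)\ge1-4\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
By construction, $(1-\delta)T(o_w,x)-3\delta\le\phi_w(x)\le T(o_w,x)/(1+\delta)$. Since $R\delta^2/C^4=Q$, Proposition~\ref{prop:chernoff}(a) gives, w.h.p.,
\[
|\E_wT(o_w,x)-T(x,V)|\le\delta\qquad\text{and}\qquad\E_w[T(o_w,x)T(o_w,y)]\le T^2(x,y)+\delta.
\]
Together with~\eqref{eq:Tmass} and $T\le K$, these bounds give (a)--(c). The first two claims in (d) follow from (a). The last holds because $\E_xL(x,V)=\E_w(\E_x\phi_w(x))^2\ge(1-2\eps)^2$.
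\end{proof}

\paragraph{Bundles.}
For each label $w$ we draw $J:=\lfloor d/(Rb)\rfloor$ independent \textbf{bundles}. A bundle of $w$ consists of $b\phi_w(y)$ independent random walks of length $2M$ from each node $y$. The nodes with $\phi_w(y)>0$ are its \emph{sources}; each starts at least $b/Q$ walks. Over all bundles, at most $RJb\le d$ walks start at any node, and the number of walks is between $(1-2\eps)RJNb$ and $RJNb$.

Fix a bundle, and let $c_i(x)$ be the number of its walks that are at $x$ at time $i$. The \textbf{spliced walk} moves from $x$ at time $i$ by choosing one of these $c_i(x)$ walks uniformly and following it for one step. Its transition matrices $\widehat P_i$ satisfy $c_i\widehat P_i=c_{i+1}$. So for every measure $\nu$ and every $\rho>0$,
\begin{equation}\label{eq:dominate}
\nu\le\rho\, c_i\quad\Longrightarrow\quad\nu\widehat P_i\le\rho\, c_{i+1}.
\end{equation}
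For a source $y$, let $\mu_i^y$ be the law at time $i$ of the spliced walk from $y$. Define the spread part of $\mu_M^y$, and the mass that this part misses, by
\[
\nu^y(x):=\min\Big\{\mu_M^y(x),\ \frac{C\,c_M(x)}{Nb}\Big\},\qquad g(y):=1-\nu^y(V).
\]

We run \Split\ a second time, on the following process. Pick a uniformly random walk among those of all bundles. The seed consists of its bundle and its source. The chain is the spliced walk from that source, and $Y_i:=\{x:c_i(x)\ge b/Q\}$.

\begin{lemma}\label{lem:spread}
W.h.p., either this call returns a split, or the average of $g$ over the seeds is at most $2\eps$.
\end{lemma}
\begin{proof}
We first check that this is a walk process. (W1) is clear. The joint law of the bundle and $X_i$ is proportional to $c_i(x)$. The expected number of walks at $x$ at time $i$, over all bundles, is at most $RJb$. W.h.p.\ the actual number is at most $\frac32RJb$, which gives (W2).

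For (W3), fix a bundle and condition on the first $i$ steps of its walks. For $A\subseteq Y_i$, the quantity $\sum_{x\in A}\widehat P_i(x,B)$ is a sum of independent variables in $[0,Q/b]$, with mean $\sum_{x\in A}P(x,B)$. By Proposition~\ref{prop:chernoff}(b), it violates (W3) with probability at most $\exp(-sb/Q^3)$, where $s=|A|+|B|$. At most $(2N)^s$ pairs $(A,B)$ have total size $s$. So (W3) holds w.h.p.

Suppose no split is returned. By Lemma~\ref{lem:split}, we may assume that trajectories are narrow with probability at most $\eps$. Also $\Pr(X_i\notin Y_i)\le2/Q$ for each $i$. Hence, with probability at least $1-2\eps$, some $i\le M$ satisfies
\[
\mu_i^y(X_i)\le\frac QN\le\frac{Q^2c_i(X_i)}{Nb}.
\]
Fix the seed. By~\eqref{eq:dominate}, the probability that this happens and $X_M=x$ is at most $(M+1)Q^2c_M(x)/(Nb)$. It is also at most $\mu_M^y(x)$, and thus at most $\nu^y(x)$. Summing over $x$ and averaging over the seeds proves the lemma.
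\end{proof}

Next we show that a source with small $g(y)$ reaches nearly all of $U(y,\cdot)$.

\begin{lemma}\label{lem:cover}
W.h.p., for every bundle, every source $y$ of it and every $Z\subseteq V$,
\[
\mu_{2M}^y(Z)\ge U(y,Z)-g(y)-2\delta.
\]
\end{lemma}
\begin{proof}
Fix a bundle, $i\in\{0,M\}$ and $f:V\to[0,1]$. Let $\nu$ be a measure of mass at most one that is determined by the first $i$ steps of the walks and satisfies $\nu\le\rho\, c_i$. We claim that
\begin{equation}\label{eq:mart}
\Pr\big(|\nu\widehat P_i\cdots\widehat P_{i+M-1}f-\nu P^Mf|\ge t\big)\le2\exp\big(-2t^2/(M\rho)\big).
\end{equation}
Let $\nu_j:=\nu\widehat P_i\cdots\widehat P_{j-1}$ and $f_j:=P^{i+M-j}f$. Summing over the walks $\pi$ of the bundle,
\[
\nu_{j+1}f_{j+1}-\nu_jf_j=\sum_\pi a_\pi\big(f_{j+1}(\pi_{j+1})-f_j(\pi_j)\big),\qquad a_\pi:=\frac{\nu_j(\pi_j)}{c_j(\pi_j)}.
\]
Given the first $j$ steps, the terms are independent, have mean zero, and lie in intervals of length $a_\pi$. We have $a_\pi\le\rho$ by~\eqref{eq:dominate}, and $\sum a_\pi\le1$. So $\sum a_\pi^2\le\rho$. Applying the moment bound of Proposition~\ref{prop:chernoff}(a) to the $M$ steps in turn, and then Markov's inequality, gives~\eqref{eq:mart}.

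We use~\eqref{eq:mart} twice. First let $i=0$, let $\nu$ be the point mass at $y$, and take $\rho=Q/b$, $f=T(\cdot,z)/C$ and $t=\delta/C$. W.h.p., $\sum_x\mu_M^y(x)T(x,z)\ge U(y,z)-\delta$ for all $z$.

Next take $i=M$, $\nu=\nu^y$, $\rho=C/(Nb)$, $f=\one_Z$ and $t=\delta$. The failure probability is below $e^{-QN}$, so w.h.p.\ the estimate holds for all $2^N$ sets $Z$. Since $\mu_M^y\ge\nu^y$ and $K\ge T$,
\[
\mu_{2M}^y(Z)\ge\sum_x\nu^y(x)T(x,Z)-\delta\ge\sum_x\mu_M^y(x)T(x,Z)-g(y)-\delta\ge U(y,Z)-g(y)-2\delta.\qedhere
\]
\end{proof}

Let $h(y)$ be the probability that the spliced walk from the source $y$ uses an edge that has been deleted. Define
\[
\defect(y):=g(y)+\big(1-U(y,V)\big)+h(y).
\]

\begin{lemma}\label{lem:defect}
In $\Ot(m)$ total time we can maintain, for every source of every bundle, a non-decreasing estimate that w.h.p.\ is always within $\eta$ of its defect.
\end{lemma}
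\begin{proof}
We estimate the first two terms once. Let $q(x,y)$ be the probability that the spliced walk, run backwards from $x$ at time $M$, ends at $y$. Expanding both sides as sums over paths gives $c_0(y)\mu_M^y(x)=c_M(x)q(x,y)$. Hence, in a bundle of $w$,
\[
1-g(y)=\sum_x\frac{c_M(x)}{Nb}\,\min\Big\{\frac{Nq(x,y)}{\phi_w(y)},\,C\Big\}.
\]
Draw $R$ nodes $x$ with probability proportional to $c_M(x)$, and run $NR$ backward walks from each. Since $\delta\le\phi_w(y)\le C$, Observation~\ref{obs:estimate}(a) gives each minimum to within $\delta$. Averaging, and multiplying by the known total $\sum_xc_M(x)/(Nb)\le1$, gives every $g(y)$ to within $2\delta$. This takes $\Ot(NR^2)=\Ot(Nb)$ time for each of the $RJ\le d/b$ bundles.

The value $U(y,V)$ is the mean of $T(x,V)$ over the endpoint $x$ of an $M$-step random walk from $y$. By Lemma~\ref{lem:labels}(b), averaging $\E_w\phi_w(x)$ over $R$ such walks estimates it to within $6\delta$.

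To estimate $h$, set $\tilde h_{2M}:=0$. For $i<2M$, give each of the $c_i(x)$ steps leaving $x$ at time $i$ the value $1$ if its edge is deleted, and otherwise the value of $\tilde h_{i+1}$ at its head. Let $\tilde h_i(x)$ be the average of these values, rounded down to a multiple of $\eta/(4M)$. By induction, $h(y)-\eta/2\le\tilde h_0(y)\le h(y)$. Each $\tilde h_i(x)$ only increases, so it changes $O(M)$ times. Each change is passed to the steps that enter $x$ at time $i$. The total time is $\Ot(1)$ per stored step.
\end{proof}

\subsection{Lists and Classes}

\paragraph{Lists.}
From each node $u$ we draw $d$ further random walks, of length $4M$. A walk that is at $z$ at time $2M$ receives the label $w$ with probability $\phi_w(z)/R$, and no label with the remaining probability. This is well defined by Lemma~\ref{lem:labels}(a). The walks from $u$ with label $w$ form the \textbf{list} $(u,w)$. We cut each list into \textbf{blocks} of $R$ walks and ignore the remainder. Define
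\[
p(u,w):=\frac1R\,\E_z[K^2(u,z)\phi_w(z)],\qquad\hat p(u,w):=\frac1R\,\E_z[L(u,z)\phi_w(z)].
\]
Thus $p(u,w)$ is the probability that a walk from $u$ joins the list. The algorithm computes $\hat p(u,w)$, which we call the \emph{weight} of the list. By Lemma~\ref{lem:labels},
\begin{equation}\label{eq:weights}
p(u,w)\ge\hat p(u,w)-\frac\delta R,\qquad\sum_wp(u,w)\le1,\qquad\E_u\sum_w\hat p(u,w)\ge1-6\eps.
\end{equation}
For the last bound, the left side equals $\E_z[L(z,V)\,\E_w\phi_w(z)]$, and both factors lie in $[0,1]$.

Given their labels, the walks are independent. In the list $(u,w)$, the position at time $2M$ has density
\[
\kappa_{u,w}(z):=\frac{K^2(u,z)\phi_w(z)}{R\,p(u,w)}
\]
with respect to the uniform distribution. The endpoint lies in a set $S$ with probability $\E_z[\kappa_{u,w}(z)K^2(z,S)]$. A block is \textbf{unlucky for $S$} if the fraction of its walks that end in $S$ falls short of this probability by more than $\eta$.

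\begin{lemma}\label{lem:lists}
W.h.p.:
\begin{enumerate}
\item[(a)] The length of each list $(u,w)$ is within $\delta d/R$ of $p(u,w)d$.
\item[(b)] For every $B\subseteq V$ and every block of a list $(u,w)$, with endpoints $y_1,\dots,y_R$,
\[
\frac1R\sum_{i=1}^RU(y_i,B)\le\E_z[\kappa_{u,w}(z)\,(K^2U)(z,B)]+\delta.
\]
\item[(c)] For every $S\subseteq V$, fewer than $N$ blocks in total are unlucky for $S$.
\item[(d)] The walks of all bundles and lists traverse each edge at most $\lambda^3$ times in total.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Proposition~\ref{prop:chernoff}(a). For (b) and (c), condition on the labels of all walks. Since $U\le C$, the same bound shows that $\frac1R\sum_iU(y_i,x)$ is within $\delta$ of its mean, for every block and every node $x$. Multiplying by $\one_B(x)$ and averaging over $x$ gives (b).

For (c), fix $S$. The blocks are independent, and each is unlucky with probability at most $e^{-2\eta^2R}$. There are $2^N$ sets $S$ and at most $(Nd)^N$ ways to choose $N$ blocks. So (c) fails with probability at most $(2Nd\,e^{-2\eta^2R})^N$.

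For (d), at most $2d$ walks start at any node. So in expectation at most two walks use a given arc at a given time, and w.h.p.\ at most $\lambda^2$ do. An edge has two arcs, and $8M\le\lambda$.
\end{proof}

A list $(u,w)$ is \textbf{proper} if $\hat p(u,w)\ge\eps/R$ and its length is at most $(1+\eta)\hat p(u,w)d$. By~\eqref{eq:weights} and Lemma~\ref{lem:lists}(a), a proper list satisfies
\begin{equation}\label{eq:proper}
\hat p(u,w)/2\le p(u,w)\le(1+2\eta)\,\hat p(u,w),
\end{equation}
and its blocks contain at least $\hat p(u,w)d/2$ walks.

\paragraph{Classes.}
For each \textbf{class} $j\in[R]$, draw a uniform node $z_j$ and let $\psi_j(u):=L(z_j,u)/(1+\delta)$. By Lemma~\ref{lem:labels}(d), $\psi_j\le C$ and $\E_u\psi_j(u)\le1$. By Proposition~\ref{prop:chernoff}(a), w.h.p., for all $u,u'$,
\begin{equation}\label{eq:classes}
\E_j\psi_j(u)\le1,\qquad\E_{j,u}\psi_j(u)\ge1-5\eps,\qquad\E_j[\psi_j(u)\psi_j(u')]\le L^2(u,u')+\delta.
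\end{equation}
For each $j$, node $u$ assigns $\lfloor d\psi_j(u)/R\rfloor$ of its outgoing arcs to the pair $(u,j)$, using no arc twice. Every edge with an unassigned arc is released immediately. There are at most $5\eps Nd+NR=O(\eps m)$ such edges.

\subsection{The \Delete\ Algorithm}

The algorithm keeps one bundle for each label and one block for each list, and replaces them when they are too damaged. Its state is as follows.
\begin{itemize}
\item A source of a bundle is \emph{usable} while its estimated defect is at most $2\eta$. A bundle of $w$ is \emph{worn} if $\E_y[\phi_w(y)\one(y\text{ usable})]<1-\eta$. The \emph{active} bundle of $w$ is its first bundle that is not worn. If there is none, the label is \emph{dead}.
\item A node is \emph{on} if it is a usable source of some active bundle.
\item A walk in a block is \emph{good} if it uses no deleted edge and its endpoint is on. A block is \emph{valid} if at least $(1-5\eta)R$ of its walks are good. Each list either has a \emph{current} block or is \emph{dead}. Lists that are not proper are dead from the start. The others begin with their first block.
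\end{itemize}
Labels and lists that are not dead are \emph{live}. Note that $L^2(u,u')=\sum_w\phi_w(u')\hat p(u,w)$. We define
\[
\loss(u,u'):=\sum_{w:\ (u,w)\text{ dead}}\phi_w(u')\,\hat p(u,w),
\]
and call $u,u'$ \textbf{linked} if $\loss(u,u')+\loss(u',u)<\frac12L^2(u,u')$. This can be tested in $\Ot(R)$ time. Finally, let
\[
\score(u,j):=\E_{u'}[\psi_j(u')\one(u,u'\text{ linked})].
\]
Scores never increase. To \emph{check} a pair $(u,j)$, we estimate its score from $\lambda^2$ fresh nodes $u'$, drawn with probability proportional to $\psi_j(u')$. If the estimate is below $3/4$, we \emph{drop} the pair for good. The samples are drawn after the state is fixed, so w.h.p.\ every estimate is within $\eta$ of the true score.

\begin{algo}\label{alg:delete}
$\Delete(e)$:
\begin{enumerate}
\item Mark $e$ as deleted. Update the estimated defects, the active bundles and the set of nodes that are on.
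\item In each live list, discard the current block and move to the next one until the current block is valid. If no block is left, the list dies.
\item Check all pairs $(u,j)$ such that a list of $u$ has just died. If at least $N/(10C)$ lists have died since the last \emph{full check}, perform a full check, that is, check every pair.
\item Release every edge that has an arc assigned to a dropped pair.
\item For each node $v$ and class $j$, consider the undeleted, unreleased edges $\{u,v\}$ whose arc $(u,v)$ is assigned to $(u,j)$. If there are any, keep one as the \emph{representative} of $v$ and $j$.
\end{enumerate}
The output $H$ consists of the representatives and the undeleted edges on the walks of the active bundles and current blocks.
\end{algo}

At the end of preprocessing we run these steps once with no deleted edge, and perform a full check. From now on we assume that all the high-probability events above hold. We begin with the stretch.

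\begin{lemma}\label{lem:linked}
After each update, any two linked nodes are at distance at most $12M$ in $H$.
\end{lemma}
\begin{proof}
Let $y$ be on, and let $Z$ be the set of nodes at distance more than $2M$ from $y$ in $H$. Take an active bundle in which $y$ is usable, so that $\defect(y)\le3\eta$. Its spliced walk from $y$ can end in $Z$ only by using a deleted edge. So Lemma~\ref{lem:cover} gives $U(y,Z)\le h(y)+g(y)+2\delta$, and
\begin{equation}\label{eq:on}
U(y,V\setminus Z)\ge1-\defect(y)-2\delta\ge1-4\eta.
\end{equation}

For a node $u$, let $B_u$ be the ball of radius $6M$ around $u$ in $H$, and let
\[
f_u(z):=1-(K^2U)(z,B_u)\in[0,1].
\]
Consider a live list $(u,w)$. By~\eqref{eq:on}, the endpoint $y$ of each good walk in its current block has $U(y,B_u)\ge1-4\eta$. The block is valid, so Lemma~\ref{lem:lists}(b) gives $\E_z[\kappa_{u,w}(z)f_u(z)]\le9\eta+\delta\le10\eta$. Using $L\le K^2+\delta$, then~\eqref{eq:proper} and $\hat p(u,w)\ge\eps/R$, we get
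\[
\frac1R\,\E_z[L(u,z)\phi_w(z)f_u(z)]\le10\eta\,p(u,w)+\frac\delta R\le12\eta\,\hat p(u,w).
\]
For a dead list, the left side is at most $\hat p(u,w)$. Multiplying by $\phi_w(u')$ and summing over $w$ gives
\begin{equation}\label{eq:side}
\E_z[L(u,z)L(u',z)f_u(z)]\le12\eta\,L^2(u,u')+\loss(u,u').
\end{equation}

Suppose $B_u$ and $B_{u'}$ are disjoint. Then $f_u+f_{u'}\ge1$ everywhere, since $(K^2U)(z,V)\le1$. Adding~\eqref{eq:side} to the same inequality with $u$ and $u'$ exchanged, we obtain
\[
L^2(u,u')\le24\eta\,L^2(u,u')+\loss(u,u')+\loss(u',u).
\]
As $24\eta<1/2$, the nodes $u$ and $u'$ are not linked.
\end{proof}

\begin{lemma}\label{lem:stretch}
After each update, the endpoints of every undeleted, unreleased edge are at distance at most $24M+1$ in $H$.
\end{lemma}
\begin{proof}
We first show that a pair $(u,j)$ that has not been dropped has score above $1/2$. At its last check the score was at least $3/4-\eta$. Since then no list of $u$ has died, and fewer than $N/(10C)$ other nodes have lost a list. Only these nodes can have stopped being linked to $u$. As $\psi_j\le C$, the score has fallen by at most $1/10$.

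Now let $\{u,v\}$ be undeleted and unreleased, with its arc $(u,v)$ assigned to $(u,j)$. Let $\{x,v\}\in H$ be the representative of $v$ and $j$. Neither $(u,j)$ nor $(x,j)$ has been dropped, so both have score above $1/2$. Since $\E_{u'}\psi_j(u')\le1$, some node $u'$ is linked to both $u$ and $x$. By Lemma~\ref{lem:linked}, the distance from $u$ to $x$ is at most $24M$.
\end{proof}

It remains to show that little is lost. Deaths and drops are permanent, so in the next two lemmas it suffices to consider the state after the last deletion.

\begin{lemma}\label{lem:deadlabels}
After at most $m/\lambda^5$ deletions, the fraction of dead labels is $O(\eps)$.
\end{lemma}
\begin{proof}
An unusable source has defect at least $\eta$. So a worn bundle of $w$ satisfies
\begin{equation}\label{eq:worn}
\eta<\big(1-\E_y\phi_w(y)\big)+\frac1\eta\,\E_y[\phi_w(y)\defect(y)].
\end{equation}
Both terms on the right are non-negative, and we average them over all $RJ$ bundles. The first averages to at most $2\eps$. For the second, we treat the three parts of the defect separately.
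\begin{itemize}
\item The average of $\E_y[\phi_w(y)g(y)]$ is at most $2\eps$, by Lemma~\ref{lem:spread}.
\item The average of $\E_y[\phi_w(y)(1-U(y,V))]$ is at most $1-\E_yU(y,V)=1-\E_xT(x,V)\le\eps$.
\item Started from the measure $c_0$, the spliced walk puts mass exactly one on each stored step. So $\sum_yc_0(y)h(y)$ is at most the number of steps of the bundle along deleted edges. By Lemma~\ref{lem:lists}(d), these numbers sum to at most $\lambda^3\cdot m/\lambda^5=\eps m$. As $RJNb\ge m$, the average of $\E_y[\phi_w(y)h(y)]$ is at most $\eps$.
\end{itemize}
By Markov's inequality, an $O(\eps)$ fraction of the bundles satisfy~\eqref{eq:worn}. All bundles of a dead label are worn.
\end{proof}

\begin{lemma}\label{lem:deadlists}
After at most $m/\lambda^5$ deletions,
\[
\E_u\sum_{w:\ (u,w)\ \mathrm{dead}}\hat p(u,w)=O(\eps).
\]
\end{lemma}
\begin{proof}
We show that each of three kinds of lists has total weight $O(\eps N)$.

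\textbf{Lists that are not proper.} Those with $\hat p<\eps/R$ have total weight at most $\eps N$. By Lemma~\ref{lem:lists}(a), the others satisfy $\eta\hat p\le p-\hat p+\delta/R$. By~\eqref{eq:weights}, the right side is non-negative for every list, and its sum over all lists is at most $(6\eps+\delta)N$.

\textbf{Exposed lists.} Let $\Lambda(z):=\E_w[\phi_w(z)\one(w\text{ is live at the end})]\le1$. By Lemmas~\ref{lem:labels} and~\ref{lem:deadlabels}, $\E_z[1-\Lambda(z)]=O(\eps)$. Call a proper list \emph{exposed} if $\E_z[\kappa_{u,w}(z)(1-\Lambda(z))]>\eta$. For every $z$,
\[
\E_u\sum_wp(u,w)\kappa_{u,w}(z)=\E_uK^2(u,z)\cdot\E_w\phi_w(z)\le1.
\]
So the values $p(u,w)$ of the exposed lists sum to $O(\eps N)$. By~\eqref{eq:proper}, so do their weights.

\textbf{The remaining dead lists.} Start a new \emph{phase} whenever Step~1 changes the set of active bundles. There are at most $RJ+1\le2d/b$ phases. Within a phase, the set of nodes that are on only shrinks. Let $S$ be this set at the last execution of Step~2 in some phase. Every label $w'$ that is live at the end had an active bundle at that time, so $\E_y[\phi_{w'}(y)\one_S(y)]\ge1-\eta$. Therefore
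\[
K^2(z,S)\ge L(z,S)-\delta\ge(1-\eta)\Lambda(z)-\delta\ge\Lambda(z)-2\eta.
\]
For a proper list that is not exposed, it follows that $\E_z[\kappa_{u,w}(z)K^2(z,S)]\ge1-3\eta$.

Consider a block of such a list that is discarded in this phase. It had fewer than $(1-5\eta)R$ good walks. So either at least $\eta R$ of its walks use a deleted edge, or fewer than $(1-4\eta)R$ of them end in $S$. In the second case the block is unlucky for $S$.

By Lemma~\ref{lem:lists}(d), at most $\eps m$ walks use a deleted edge. So the blocks of the first type contain at most $\eps m/\eta$ walks in total. The adversary influences $S$, but Lemma~\ref{lem:lists}(c) holds for every set. So each phase discards fewer than $N$ blocks of the second type, and over all phases these contain at most $(2d/b)NR\le\eps Nd$ walks. A dead proper list has discarded all its blocks, which contain at least $\hat p(u,w)d/2$ walks. Hence the remaining dead lists have total weight $O(\eps N)$.
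\end{proof}

\subsection{Concluding the Proof of Theorem~\ref{thm:dec}}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Suppose neither call to \Split\ returns a split. The stretch is given by Lemma~\ref{lem:stretch}. The active bundles, current blocks and representatives contribute at most
\[
2M\cdot RNb+4M\cdot NR^2+NR\le\lambda NQ^{45}\le Dn_F
\]
edges to $H$.

\textbf{Released edges.} Consider the final state. By the definition of linked nodes, Lemma~\ref{lem:labels}(a) and Lemma~\ref{lem:deadlists},
\[
\E_{u,u'}[L^2(u,u')\one(u,u'\text{ not linked})]\le4\,\E_{u,u'}\loss(u,u')=O(\eps).
\]
A dropped pair has score at most $3/4+\eta\le4/5$, and every score is at most one. Hence
\begin{align*}
\E_{j,u}[\psi_j(u)\one((u,j)\text{ dropped})]&\le5\,\E_{j,u}[\psi_j(u)(1-\score(u,j))]\\
&\le5\,\E_j[1-\E_{u'}\psi_j(u')]+5\,\E_{j,u,u'}[\psi_j(u)\psi_j(u')\one(u,u'\text{ not linked})],
\end{align*}
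which is $O(\eps)$ by~\eqref{eq:classes}. The pair $(u,j)$ has at most $d\psi_j(u)/R$ arcs. So Step~4 releases $O(\eps Nd)=O(\eps m)$ edges, in addition to the $O(\eps m)$ edges released in preprocessing.

\textbf{Running time.} Recall that $d\ge Q^{59}$ and $Nd\le3m$. The calls to \Split\ take $\Ot(m)$ time. The functions $\phi_w$ and $\psi_j$ take $\Ot(NR^2)$ time. So do the weights, using the $R\times R$ matrix with entries $\E_z[\phi_w(z)\phi_{w'}(z)]$. There are at most $2Nd$ stored walks, and the label of a walk is drawn by binary search in a table at its midpoint. The estimated defects cost $\Ot(m)$ by Lemma~\ref{lem:defect}, and each source becomes unusable at most once.

Each bundle and each block enters and leaves $H$ at most once, and we maintain $H$ by reference counts. Each edge stores the walks that use it. Each node stores the number of active bundles in which it is usable, and the walks of current blocks that end at it. At the start of a phase we recompute these data, and the number of good walks in each current block, in $\Ot(NR^2)=\Ot(Nb)$ time. There are at most $2d/b$ phases. Within a phase, a walk of a current block stops being good at most once. So Steps~1 and~2 take $\Ot(m)$ time in total.

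At most $NR$ lists die. This causes at most $NR^2$ individual checks and $10CR+1$ full checks. A check takes $\Ot(R)$ time, so Step~3 takes $\Ot(NCR^3)=\Ot(NQ^{48})$ time in total. Steps~4 and~5 take $\Ot(1)$ time for each deleted or released edge.
\end{proof}

\section{A Polylogarithmic Update Time Algorithm}\label{sec:full}

We now remove the density assumption and allow insertions.

\begin{theorem}[Formalizing Result~\ref{res:main}]\label{thm:main}
There is an absolute constant $c$ such that the following holds for all sufficiently large $n$ and all $2\le k\le(\log n)^{1/3}$. There is a randomized algorithm that, over any polynomial number of edge updates chosen by an adaptive adversary, w.h.p.\ maintains an $O(k\log k)$-spanner with at most $n^{1+1/k}$ edges in $O(\log^cn)$ amortized update time.
\end{theorem}

The first step is to apply Theorem~\ref{thm:dec} until no further split is returned. Call a graph $F$ \emph{sparse} if it has at most $Dn_F$ edges. Call it \emph{prepared} if the preprocessing of Theorem~\ref{thm:dec} has been run on it without returning a split.

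\begin{lemma}\label{lem:decomp}
W.h.p., any set of $m$ edges of $G$ can be partitioned in $\Ot(m)$ time into \emph{pieces}, each sparse or prepared, such that $\sum_Fn_F\le2Q^2n$, where the sum is over the pieces.
\end{lemma}
\begin{proof}
A call on a graph $F$ proceeds in rounds. If the remaining graph is sparse, it becomes a piece. Otherwise we preprocess it. If no split is returned, it becomes a piece. If a split is returned, we remove its subgraphs, make a recursive call on each non-empty one, and start the next round.

Each split removes at least a $\lambda^{-11}$ fraction of the remaining edges, so a call has at most $\lambda^{13}$ rounds. By~\eqref{eq:split}, the graphs $F'$ on which it recurses satisfy
\[
\sum_{F'}n_{F'}^{1+4\beta}\le\lambda^{13}Q^{-\beta}n_F^{1+4\beta}\le\tfrac12\,n_F^{1+4\beta}.
\]
So the sum of $n_F^{1+4\beta}$ at least halves from each depth of the recursion to the next. Each call produces one piece, with at most $n_F$ vertices. The pieces therefore have at most $2n^{1+4\beta}\le2Q^2n$ vertices in total. The depth is $O(\lambda)$, and the graphs at each depth are edge-disjoint, so the time is $\Ot(m)$.
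\end{proof}

We keep levels $0,1,\dots,2\lambda$, each holding one such partition. Between updates, every edge of $G$ is \emph{owned} by exactly one level. A level stops owning an edge when the edge is deleted or released. The spanner consists of the undeleted edges of all sparse pieces and the sets $H$ of all prepared pieces.

\begin{algo}\label{alg:full}
On an update to an edge $e$:
\begin{enumerate}
\item If $e$ is inserted, add it to a queue.
\item If $e$ is deleted, report this to the piece that contains $e$ on each level, if there is one. This includes pieces that have released $e$. A prepared piece that was built with $m$ edges runs $\Delete(e)$, unless it has now received more than $m/\lambda^5$ deletions. In that case it releases all its remaining edges and is destroyed.
\item While the queue is not empty, remove an edge $e'$ from it and call $\textsc{Place}(e')$. Every undeleted edge joins the queue when a piece releases it.
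\end{enumerate}
\textbf{Subroutine} $\textsc{Place}(e')$:
\begin{enumerate}
\item Find the least $i$ such that levels $0,\dots,i$ together own fewer than $2^i$ edges.
\item Destroy the pieces of these levels. Give $e'$ and all edges that they owned to level $i$, and partition these edges by Lemma~\ref{lem:decomp}.
\end{enumerate}
\end{algo}

The level $i$ always exists, because $G$ has fewer than $2^{2\lambda}$ edges.

\begin{lemma}\label{lem:place}
W.h.p., during the first $t$ updates, the edge sets passed to Lemma~\ref{lem:decomp} have total size $\Ot(t)$.
\end{lemma}
\begin{proof}
Consider any moment during these updates, and let $I$ be the number of calls to \textsc{Place} so far. A call that chooses level $i$ partitions at most $2^i$ edges. If $i\ge1$, then by the minimality of $i$, at least $2^{i-1}$ edges move to a higher level. After being placed, an edge moves up at most $2\lambda$ times before it is released or deleted. So the total size of all partitioned sets is at most $I+4\lambda I\le5\lambda I$.

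Each call to \textsc{Place} is caused by an insertion or a release. By Theorem~\ref{thm:dec}, pieces that are within their limit on deletions release $O(\eps)\cdot5\lambda I\le I/2$ edges in total. A piece that exceeds its limit releases at most $\lambda^5$ edges for each deletion that it received, and each deletion is reported to at most $2\lambda+1$ pieces. Thus
\[
I\le t+I/2+(2\lambda+1)\lambda^5t,
\]
and $I=O(\lambda^6t)$. This holds at every moment, so the loop in Step~3 terminates.

Each use of Theorem~\ref{thm:dec} draws fresh random bits after its input graph is fixed. By the bound just proved, only polynomially many uses begin before the first failure. A union bound shows that w.h.p.\ none of them fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After each update, every edge of $G$ either lies in a sparse piece or is an unreleased edge of a prepared piece. By Theorem~\ref{thm:dec}, its endpoints are at distance at most $24M+1=O(k\log k)$ in the output. The output contains no deleted edge, because each deletion is reported to every piece that contains the edge.

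Each piece $F$ contributes at most $Dn_F$ edges. By Lemma~\ref{lem:decomp}, the output has at most
\[
(2\lambda+1)\cdot2DQ^2n\le Q^{63}n\le n^{1+1/k}
\]
edges.

Building, maintaining and destroying a partition of $m$ edges takes $\Ot(m)$ time, by Lemma~\ref{lem:decomp} and Theorem~\ref{thm:dec}. By Lemma~\ref{lem:place}, the first $t$ updates therefore take $\Ot(t)$ time.
\end{proof}

\end{document}
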